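\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[scale=0.75]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{defi}[equation]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{notation}[equation]{Notation}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sp}{Sp}

\title[The second row of the Hodge diamond]{The second row of the Hodge diamond\\ of irreducible symplectic orbifolds}
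\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on an irreducible holomorphic symplectic manifold or orbifold of dimension at least $40$, every cohomology class of type $(p,1)$ with $p\geq 4$ is divisible by the symplectic form. The Hodge numbers $h^{p,1}$ are then determined by $b_2$, $b_3$ and one integer between $0$ and $5$. In dimensions $4$, $6$ and $10$ the same method gives sharp inequalities, attained among others by both examples of O'Grady. No assumption is made on $b_2$.
\end{abstract}

\maketitle

\section{Introduction}
A basic problem about irreducible holomorphic symplectic (IHS) varieties is to determine which Betti and Hodge numbers they can have. For smooth varieties with $b_2\geq 5$ there has been much recent progress. After the proof of the SYZ conjecture \cite{EM26,OA26}, the sharp bound $b_2\leq 23$ was obtained in dimension at least $20$ \cite{FWZ26}; see \cite{FWWZ26} for dimension six. Engel and Marquand \cite{EMq26} have reported on a classification of IHS manifolds with $b_2\geq5$, without claiming a complete proof. The arguments of \cite{FWZ26,EMq26} start from an isotropic class and the resulting Lagrangian fibration over projective space.

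Two cases are out of reach of these arguments. The first is that of singular varieties, where terminalizations of finite quotients provide many more deformation classes \cite{FM21,Men22,BGMM25}. The second is that of $b_2\leq 4$, where an isotropic class need not exist. Both features occur in Mazzon's terminalizations of quotients of Fano varieties of lines by $A_7$ and $L_2(11)$ \cite{Maz26}; see also \cite{Men22,DKPW26}. Constraints valid in this generality are scarce. The symplectic form gives $h^{p,q}\geq h^{p-2,q}$ for $p$ at most half the dimension \cite{Fuj87}, there is Salamon's linear relation \cite{Sal96}, and in dimension four the Betti numbers are bounded \cite{Gua01,FM21}.

The first row $h^{p,0}$ of the Hodge diamond of an IHS variety is prescribed by the definition. In this paper we show that, for manifolds and orbifolds, the second row is almost prescribed as well.

\begin{theorem}[Theorems \ref{thm:vanishing} and \ref{thm:three}]\label{intro:main}
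Let $X$ be an IHS orbifold of dimension $2n\geq 40$, for instance an IHS manifold. There is an integer $0\leq\varepsilon\leq 5$ such that, for $2\leq p\leq 2n-2$,
\[
h^{p,1}(X)=\begin{cases} b_3(X)/2 & \text{if $p$ is even,}\\ b_2(X)-2+\varepsilon &\text{if $p$ is odd.}\end{cases}
\]
If $2n\geq 68$, then $\varepsilon\leq 3$.
\end{theorem}

Hilbert schemes of K3 surfaces and generalized Kummer varieties have $\varepsilon=1$ \cite{GS93}. Taking the alternating sum in Theorem \ref{intro:main}, we find
\[
\chi(X,T_X)=-n(b_2-2)+(n-1)\,b_3/2-(n-2)\,\varepsilon .
\]
For a manifold, this expresses a Chern number through the cohomology of degree at most four. In every dimension, we show that $h^{p,1}$ exceeds $b_3/2$ (for even $p$) or $b_2$ (for odd $p$) by at most an absolute constant; see Corollary \ref{cor:absolute}. Theorem \ref{intro:main} also restricts the centres of divisorial contractions, such as the codimension two fixed loci in a quotient whose terminalization is an IHS orbifold; see Corollary \ref{cor:centre}.

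Some hypothesis on the dimension is necessary, since O'Grady's tenfold has $h^{5,1}>h^{3,1}$. In fact it attains equality in the estimate behind Theorem \ref{intro:main}.

\begin{theorem}[Theorem \ref{thm:sharp}]\label{intro:sharp}
Let $X$ be an IHS orbifold of dimension $2n$, and set $h=h^{n,1}-h^{n-2,1}$.
\begin{enumerate}
\item If $n=2$, then $(b_2-3)\,h\leq 23-b_2$. Equality holds for the types $\mathrm{K3}^{[2]}$ and $\mathrm{Kum}_2$.
\item If $n=3$, then $(2b_2-1)\,h\leq 114-3b_2$. Equality holds for the types $\mathrm{K3}^{[3]}$ and $\mathrm{OG6}$.
\item If $n=5$ and $h>0$, then $(17b_2-184)\,h\leq 656-18b_2$, and so $b_2\leq 24$. Equality holds for the type $\mathrm{OG10}$.
\end{enumerate}
\end{theorem}

The proofs take place in the cohomology of tensor bundles that do not occur in the de Rham complex. For an irreducible tensor bundle $E$, Verbitsky's Lefschetz theory for hyperholomorphic bundles \cite{Ver96} gives a form of Lorentzian signature on $H^2(X,\End E)$. To a primitive class of type $(p,1)$ we attach vectors $Q_1,\dots,Q_{p-1}$ in such spaces, and we observe that $Q_k$ and $Q_{p-k}$ have opposite squares. On the other hand, the Atiyah class annihilates all cohomology classes, which makes $Q_k$ orthogonal to an explicit vector. When $k$ is close to $p/2$ and $n$ is large, this vector has positive square. Then $Q_k$ and $Q_{p-k}$ both have negative square, which is absurd.

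The use of the Atiyah class as a Lie bracket is due to Kapranov \cite{Kap99}, following Rozansky and Witten \cite{RW97}; see also \cite{HS01}. It was combined with the Hodge--Riemann relations on $H^*(X,\C)$ by Jiang \cite{Jia23} and by Beckmann and Song \cite{BS22}, and the upper bound in \eqref{eq:range} is a form of the inequality of \cite{BS22}. The identity for $Q_k$ and $Q_{p-k}$ is the anticommuting version of the fact that the two marginals of a pure quantum state have the same purity. Comparing two expansions of a quartic integral is also the idea of the bootstrap bounds for Einstein manifolds in \cite{BH20}.

For manifolds with $b_2\geq 5$, our results would follow from the classification reported in \cite{EMq26}. The proofs here are independent of it, and cover orbifolds and the values $b_2=3,4$. They do not decide whether a smooth IHS variety with $b_2\leq4$ exists. We do not expect the constants $40$ and $5$ to be optimal.

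\section{Notation and Definitions}

\subsection{Representations}\label{subsec:rep}
Throughout, $n\geq2$ and $r=2n$. Let $W=\C^r$ be the standard representation of the compact group $\Sp(n)$, with its hermitian and symplectic forms. We have a decomposition into irreducible representations
\[
\End W=\C\oplus\fg\oplus\fp,
\]
where $\fg=\mathfrak{sp}(W)\simeq\Sym^2W$, and $\fp$ consists of the traceless endomorphisms that are self-adjoint for the symplectic form. We fix a basis $(Y_a)$ of $\fg$ made of hermitian matrices with $\tr(Y_aY_b)=\delta_{ab}$.

For $0\leq k\leq n$, let $E_k\subseteq\Lambda^kW$ be the primitive part. It is irreducible of dimension $d(n,k)=\binom rk-\binom r{k-2}$. For $2\leq k\leq n$ we write
\[
d_k=d(n,k),\qquad d_k'=d(n-1,k-1),\qquad d_k''=d(n-2,k-2),\qquad m_k=(k-1)(r+1-k),
\]
so that
\begin{equation}\label{eq:ratios}
\frac{d_k'}{d_k}=\frac{k(r+2-k)}{r(r+1)}=\frac1r+\frac{m_k}{r(r+1)},\qquad \frac{d_k''}{d_k'}=\frac{m_k}{(r-1)(r-2)}.
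\end{equation}
An element $A\in\End W$ acts on $\Lambda^kW$ as a derivation. Restricting to $E_k$ and projecting orthogonally back to $E_k$, we get $\widehat A\in\End E_k$. The traces of such operators that we need are computed in Appendix \ref{appendix}.

\subsection{IHS orbifolds}
\begin{defi}
An \emph{IHS orbifold} is a compact K\"ahler variety $X$ with quotient singularities, with a holomorphic symplectic form $\sigma$ on its regular locus, such that the pullback of $\sigma$ generates the algebra of reflexive forms on every finite quasi-\'etale cover of $X$.
\end{defi}

We do not ask that $X$ be terminal, nor that its regular locus be simply connected. From now on, $X$ is an IHS orbifold of dimension $r=2n$. Bundles, forms and metrics are taken in the orbifold sense, and Dolbeault cohomology is represented by harmonic forms \cite{Bai56}.

By \cite{Cam04}, $X$ has a Ricci-flat K\"ahler metric, and a finite orbifold cover of $X$ is the product of a torus and of orbifolds with holonomy $\mathrm{SU}(m)$ or $\Sp(m)$. The condition on reflexive forms leaves a single factor, so the holonomy of $X$ is $\Sp(n)$. Every unitary representation $E$ of $\Sp(n)$ therefore defines a hermitian holomorphic bundle on $X$. We call it a \emph{tensor bundle} and denote it by the same letter, except that $W$ gives the tangent bundle $T$. By a frame of a tensor bundle we mean a local unitary frame induced by a local section of the holonomy bundle.

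Since $\Omega^{2n-p}\simeq\Omega^p\simeq E_p\oplus E_{p-2}\oplus\cdots$ for $p\leq n$, we have
\begin{equation}\label{eq:hodge}
h^{2n-p,1}=h^{p,1},\qquad h^{p,1}-h^{p-2,1}=h^1(E_p)\quad (p\leq n).
\end{equation}
Moreover $h^{1,1}=h^1(T)=b_2-2\geq1$ and $h^{2,1}=b_3/2$.

\section{Hodge--Riemann relations for tensor bundles}

The metric identifies the bundle $\Lambda^{0,1}$ with $T$ as a smooth bundle with connection. Hence $\Lambda^{0,1}$ has a parallel antilinear isometry $J$ with $J^2=-1$, which we extend multiplicatively to $\Lambda^{0,*}$. In a unitary frame $u_1,Ju_1,\dots,u_n,Ju_n$ of $\Lambda^{0,1}$, set
\[
t=\sum_i u_i\wedge Ju_i .
\]
This is a constant multiple of $\bar\sigma$, so $H^{2k}(\cO_X)=\C\,t^k\neq0$ for $k\leq n$. There are constants $c_1,c_2>0$ such that
\begin{equation}\label{eq:pointwise}
u\wedge Ju\wedge t^{n-1}=c_1|u|^2\,t^n,\qquad v\wedge Jv\wedge t^{n-2}=-c_2|v|^2\,t^n
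\end{equation}
for all $u\in\Lambda^{0,1}$ and all $v\in\Lambda^{0,2}$ orthogonal to $t$. Indeed, by Schur's lemma it suffices to check the signs on $u=u_1$ and $v=u_1\wedge u_2$.

Let $E$ be a tensor bundle with frame $(e_i)$. For an $E$-valued $(0,k)$-form $\xi=\sum\xi^ie_i$, we define the $E^*$-valued form $\xi^\dagger=\sum (J\xi^i)\,e_i^*$. The next lemma is a special case of the results of \cite{Ver96}. We include the proof, which is local and so applies to orbifolds.

\begin{lemma}\label{lem:harmonic}
The $\bar\partial$-Laplacian $\Box$ of tensor bundles commutes with multiplication by $t$, with its adjoint $\Lambda_t$, and with $\xi\mapsto\xi^\dagger$. Holomorphic sections of tensor bundles are parallel.
\end{lemma}
\begin{proof}
The operator $\sqrt2(\bar\partial+\bar\partial^*)$ is the Dirac operator twisted by $E$, and the scalar curvature vanishes. The Lichnerowicz formula reads $2\Box=\nabla^*\nabla+\mathcal R$. Here $\mathcal R$ is a real linear combination of operators $Z\otimes Z'$, where $Z$ and $Z'$ lie in the Lie algebra of $\Sp(n)$ and act on $\Lambda^{0,*}$ and on $E$ respectively. The three operators in the statement are parallel and commute with every such $Z\otimes Z'$. Finally $\mathcal R=0$ on $\Lambda^{0,0}\otimes E$.
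\end{proof}

We identify $H^1(E)$ with the space of harmonic forms. The equality $\sum_i\xi^i\wedge J\eta^i=\langle\xi,\eta\rangle\,t$ in $H^2(\cO_X)$ defines a hermitian form on $H^1(E)$, which is positive definite by \eqref{eq:pointwise}.

\begin{notation}
For $A,A'\in H^2(\End E)$, define $(A,A')\in\C$ by
\[
\tr(AA')=(A,A')\,t^2\quad\text{in }H^4(\cO_X).
\]
We write $t$ also for $t\cdot\mathrm{id}_E$, so that $\tr A=(A,t)\,t$ and $(t,t)=\rk E$. We set $(A^*)^i_j=J(A^j_i)$ on harmonic representatives, and denote by $\cH(E)$ the real vector space of classes with $A^*=A$. By Lemma \ref{lem:harmonic}, $*$ commutes with harmonic projection. So it can be computed on any closed representative whose image under $*$ is closed.
\end{notation}

\begin{prop}\label{prop:lorentz}
Let $E$ be an irreducible tensor bundle. If $A\in H^2(\End E)$ is nonzero and $(A,t)=0$, then $(A,A^*)<0$. In particular, the form $(\ ,\ )$ on $\cH(E)$ is positive on $t$ and negative definite on $t^\perp$.
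\end{prop}
\begin{proof}
Take $A$ harmonic. Then $\Lambda_tA$ is a parallel endomorphism of $E$, hence a scalar. Its trace vanishes, because $\tr A$ is harmonic and exact. Thus all entries of $A$ are pointwise orthogonal to $t$. Now $\tr(AA^*)=\sum_{i,j}A^i_j\wedge JA^i_j$, and we conclude by \eqref{eq:pointwise} after multiplying by $t^{n-2}\sigma^n$ and integrating.
\end{proof}

\subsection{Partial traces}
For $\xi,\eta\in H^1(E)$, let $\xi\eta^\dagger\in H^2(\End E)$ be the class with entries $\xi^i\wedge J\eta^j$. Its trace is $\langle\xi,\eta\rangle t$, and $(\xi\eta^\dagger)^*=\eta\xi^\dagger$.

\begin{lemma}\label{lem:marginals}
Let $E'$ and $E''$ be irreducible tensor bundles, and let $\xi_1,\dots,\xi_h\in H^1(E'\otimes E'')$ be orthonormal. Let $Q'\in\cH(E')$ and $Q''\in\cH(E'')$ be the two partial traces of $\frac1h\sum_i\xi_i\xi_i^\dagger$. Then
\[
h\,(Q',Q')+(Q'',Q'')\geq0 .
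\]
Equality holds if $h=1$ or if $E''=\cO_X$.
\end{lemma}
\begin{proof}
Let $Q'_{ij}$ and $Q''_{ij}$ be the partial traces of $\xi_i\xi_j^\dagger$. Use indices $a,b$ for $E'$ and $u,v$ for $E''$. As $1$-forms anticommute,
\begin{align*}
\tr(Q'_{ii}Q'_{jj})&=\sum\xi_i^{au}\wedge J\xi_i^{bu}\wedge\xi_j^{bv}\wedge J\xi_j^{av}\\
&=-\sum(\xi_i^{au}\wedge J\xi_j^{av})\wedge(\xi_j^{bv}\wedge J\xi_i^{bu})=-\tr(Q''_{ij}Q''_{ji}).
\end{align*}
Put $S_{ij}=Q''_{ij}-\delta_{ij}Q''$. These classes are traceless, $S_{ij}^*=S_{ji}$, and $\sum_iS_{ii}=0$. Summing over $i$ and $j$, we obtain
\[
h^2(Q',Q')+h\,(Q'',Q'')=-\sum_{i,j}(S_{ij},S_{ij}^*),
\]
which is nonnegative by Proposition \ref{prop:lorentz}. In the two special cases all $S_{ij}$ vanish.
\end{proof}

\section{The Casimir class}

The curvature of $X$ is a $(0,1)$-form with values in $T^*\otimes\fg$, which represents the Atiyah class. It is nonzero, and it is harmonic because $X$ is Ricci-flat. Let $\alpha$ be its positive multiple with $\langle\alpha,\alpha\rangle=1$, and write $\alpha=\sum\alpha^a_m\,e_m^*\otimes Y_a$.

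Recall that the curvature of a hyperk\"ahler metric is a real section of $\Sym^4T$ \cite{Sal82,HS01}. This has two consequences. First, $\alpha$ takes values in $\Sym^3T$ once $T^*$ is identified with $T$ by $\sigma$. Second, $J\alpha^a_m=c\sum_l\sigma^{ml}\alpha^a_l$ for a constant $c$, where $(\sigma^{ml})$ is the matrix of the Poisson bivector. Hence
\[
B^{ab}\coloneqq\sum_m\alpha^a_m\wedge J\alpha^b_m=c\sum_{m,l}\sigma^{ml}\alpha^a_m\wedge\alpha^b_l
\]
is symmetric in $a$ and $b$.

\begin{defi}
The \emph{Casimir class} of a tensor bundle $E$ is $C_E=\sum B^{ab}\,Y_aY_b\in\cH(E)$, where the $Y_a$ act through the representation $E$. We set
\[
C=C_T,\qquad C_0=C-t/r,\qquad y=(C,C),\qquad e=1/r-y .
\]
\end{defi}

The matrix $B$ is the partial trace of $\alpha\alpha^\dagger$ over one of the three factors of $T^{\otimes3}$, and $C$ is its partial trace over two of them. In particular $(C,t)=1$. The class $C_0$ takes values in $\fp$, and $(C_0,C_0)=-e$. We also need the class $\tau=\sum B^{ab}\,Y_a\otimes Y_b\in\cH(T\otimes T)$.

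\begin{lemma}\label{lem:invariance}
For every tensor bundle $E$ and every $\xi\in H^1(E)$ we have $(\xi\xi^\dagger,C_E)=0$. If $\xi\in H^1(T^{\otimes p})$ is symmetric or alternating, $p\geq2$, and $Q_k\in\cH(T^{\otimes k})$ is the partial trace of $\xi\xi^\dagger$ over $p-k$ factors, then
\[
(Q_1,C)+(p-1)(Q_2,\tau)=0 .
\]
\end{lemma}
\begin{proof}
As $\bar\partial\xi=0$, the curvature of $E$ applied to $\xi$ equals $\bar\partial\nabla^{1,0}\xi$. So $\alpha\cdot\xi=0$ in $H^2(T^*\otimes E)$. Applying $\alpha$ once more and contracting with the Poisson bivector gives $C_E\,\xi=0$ in $H^3(E)$. Pairing with $\xi^\dagger$ proves the first claim. The Casimir class of $T^{\otimes p}$ is the sum of $p$ copies of $C$, one for each factor, and of $p(p-1)$ copies of $\tau$, one for each ordered pair of factors. This gives the second claim.
\end{proof}

\begin{prop}\label{prop:rank}
For every irreducible tensor bundle $E$,
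\[
\bigl(h^1(E)+\rk E\bigr)\,(C_E,C_E)\leq(C_E,t)^2 .
\]
\end{prop}
\begin{proof}
Write $h=h^1(E)$, $d=\rk E$ and $s=(C_E,t)$. If $h=0$, the claim follows from Proposition \ref{prop:lorentz}. Otherwise let $P=\frac1h\sum\xi_i\xi_i^\dagger$ for an orthonormal basis of $H^1(E)$. We have $(P,t)=1$, $(P,C_E)=0$ by Lemma \ref{lem:invariance}, and $(P,P)=-1/h$ by Lemma \ref{lem:marginals} with $E''=\cO_X$. The Cauchy--Schwarz inequality for the projections of $P$ and $C_E$ to $t^\perp$ reads
\[
\frac{s^2}{d^2}\leq\Bigl(\frac1d+\frac1h\Bigr)\Bigl(\frac{s^2}d-(C_E,C_E)\Bigr),
\]
which is equivalent to the claim.
\end{proof}

We now compute these numbers for the bundles $E_k$.

\begin{lemma}\label{lem:casimir}
For $2\leq k\leq n$ we have $(C_{E_k},t)=d_k'$ and $(C_{E_k},C_{E_k})=y\,d_k'+(1-7y)\,d_k''$.
\end{lemma}
\begin{proof}
The first formula follows from \eqref{eq:A1}. For an invariant $4$-linear form $F$ on $\fg$, define the number $[F]$ by $\sum B^{ab}B^{cd}F(Y_a,Y_b,Y_c,Y_d)=[F]\,t^2$. With traces taken in $W$, we have
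\begin{align*}
[\tr(Y_aY_b)\tr(Y_cY_d)]&=1, & [\tr(Y_aY_c)\tr(Y_bY_d)]&=-y,\\
[\tr(Y_aY_bY_cY_d)]&=y, & [\tr(Y_aY_cY_bY_d)]&=y/2 .
\end{align*}
The two identities on the left say that $(C,t)=1$ and $(C,C)=y$. The upper right one says that $(B,B)=-(C,C)$, which is Lemma \ref{lem:marginals} for the single class $\alpha\in H^1(T\otimes\fg)$. For the last one, Lemma \ref{lem:invariance} applied to $\alpha\in H^1(T^{\otimes3})$ gives $(B,\tau)=-y/2$. Under $T\otimes T\simeq\End T$, the operator $Y_a\otimes Y_b$ becomes $Z\mapsto-Y_aZY_b$, so $(B,\tau)=-[\tr(Y_aY_cY_bY_d)]$.

Set $N=(C_{E_k},C_{E_k})$. By \eqref{eq:A1}, the trace of $[Y_a,Y_c]\,[Y_b,Y_d]$ in $E_k$ is $d_k'$ times its trace in $W$. Expanding the commutators, we get
\[
[\tr_{E_k}(Y_aY_cY_bY_d)]-N=d_k'\,(y/2-y).
\]
Now polarize the quartic identity \eqref{eq:A2} and apply $[\,\cdot\,]$. After multiplying by $3$, we find
\[
3N-\tfrac12\,y\,d_k'=(d_k'-6d_k'')\cdot\tfrac52\,y+3d_k''\,(1-2y),
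\]
and the formula for $N$ follows.
\end{proof}

\begin{prop}\label{prop:decomposition}
For $2\leq k\leq n$, define $G_k\in\cH(E_k)$ by
\[
C_{E_k}=\frac{d_k'}{d_k}\,t+\frac{r-2k+4}{r+2}\,\widehat{C_0}+G_k .
\]
Then $G_k$ is orthogonal to $\widehat A$ for every $A\in H^2(\End T)$, and the three summands are pairwise orthogonal. Moreover
\begin{equation}\label{eq:norms}
(\widehat{C_0},\widehat{C_0})=-d_k'\,\frac{(r-2k)(r+2)}{(r-2)(r-2k+4)}\,e,\qquad (G_k,G_k)=-d_k'\,m_k\,\gamma,
\end{equation}
where
\[
\gamma=\frac{3(r+6)(y-y_0)}{(r-1)(r^2-4)},\qquad y_0=\frac2{(r+1)(r+6)} .
\]
Finally,
\begin{equation}\label{eq:range}
y_0\leq y\leq\frac1{r+b_2-2}\leq\frac1{r+1}.
\end{equation}
\end{prop}
\begin{proof}
By Schur's lemma, the images of $\C$, $\fg$ and $\fp$ in $\End E_k$ are orthogonal for the trace form. Together with Lemma \ref{lem:casimir}, this gives $(G_k,t)=0$. If $A$ takes values in $\fg$, then $(C_{E_k},\widehat A)=0$, because $B$ is symmetric and $\fg$ has no invariant symmetric cubic form. Hence $(G_k,\widehat A)=0$. If $A$ takes values in $\fp$, then $(G_k,\widehat A)=0$ by \eqref{eq:A3} and \eqref{eq:A4}.

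The first formula in \eqref{eq:norms} is \eqref{eq:A4}. Since $(r-2k)(r-2k+4)=r^2-4-4m_k$, the middle summand has square $-d_k'\,e\,\bigl(1-4m_k/(r^2-4)\bigr)$. By Lemma \ref{lem:casimir} and \eqref{eq:ratios},
\[
(G_k,G_k)=d_k'\,m_k\Bigl(\frac{1-7y}{(r-1)(r-2)}-\frac1{r(r+1)}+\frac{4e}{r^2-4}\Bigr)=-d_k'\,m_k\,\gamma .
\]
Proposition \ref{prop:lorentz} gives $\gamma\geq0$, that is, $y\geq y_0$. The upper bound on $y$ is Proposition \ref{prop:rank} for $E=T$.
\end{proof}

\section{Hodge numbers of IHS orbifolds}

\begin{notation}\label{not:Q}
Let $3\leq p\leq n$, and let $\xi_1,\dots,\xi_h\in H^1(E_p)$ be orthonormal, with $h\geq1$. Inside $T^{\otimes p}$ we have $E_p\subseteq E_k\otimes E_{p-k}$. We denote by $Q_k\in\cH(E_k)$ the partial trace of $\frac1h\sum\xi_i\xi_i^\dagger$ over $p-k$ factors, and we set $x=(Q_1,C)$.
\end{notation}

As the $\xi_i$ are alternating, $Q_k$ does not depend on the choice of the factors. We have $(Q_k,t)=1$, and $(Q_k,\widehat A)=k\,(Q_1,A)$ for $A\in H^2(\End T)$. Lemma \ref{lem:marginals} gives
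\begin{equation}\label{eq:opposite}
h\,(Q_k,Q_k)+(Q_{p-k},Q_{p-k})\geq0 .
\end{equation}

\begin{lemma}\label{lem:D}
For $2\leq k\leq p$, the class $Q_k$ is orthogonal to
\[
D_k\coloneqq\frac{k(r+2-p)}{r(r+1)}\,t+\frac{r+4-2p}{r+2}\,\widehat{C_0}+\frac{p-1}{k-1}\,G_k\ \in\ \cH(E_k).
\]
\end{lemma}
\begin{proof}
By Lemma \ref{lem:invariance}, $(Q_2,\tau)=-x/(p-1)$. Therefore
\[
(Q_k,C_{E_k})=kx+k(k-1)(Q_2,\tau)=\frac{p-k}{p-1}\,kx=\frac{p-k}{p-1}\,(Q_k,\widehat C).
\]
Thus $Q_k$ is orthogonal to $(p-1)C_{E_k}-(p-k)\widehat C$. Since $\widehat C=\frac kr\,t+\widehat{C_0}$, Proposition \ref{prop:decomposition} and \eqref{eq:ratios} show that this class equals $(k-1)D_k$.
\end{proof}

\subsection{Classes of type $(p,1)$ in high dimension}
By \eqref{eq:hodge}, Theorem \ref{intro:main} is the combination of the next two results.

\begin{theorem}\label{thm:vanishing}
If $n\geq20$, then $H^1(X,E_p)=0$ for $4\leq p\leq n$.
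\end{theorem}
\begin{proof}
Suppose not, and use Notation \ref{not:Q} with $h=1$. Let $k$ be $\lfloor p/2\rfloor$ or $\lceil p/2\rceil$, so that $k\geq2$ and $p-1\leq2k$. We claim that $(D_k,D_k)>0$. Granting this, $D_k^\perp$ is negative definite by Proposition \ref{prop:lorentz}, and it contains the nonzero vector $Q_k$ by Lemma \ref{lem:D}. Hence $(Q_k,Q_k)<0$ for both values of $k$, which contradicts \eqref{eq:opposite}.

We prove the claim. By \eqref{eq:norms} and \eqref{eq:ratios},
\begin{align*}
\frac{r(r+1)}{k\,d_k}(D_k,D_k)={}&\frac{k(r+2-p)^2}{r(r+1)}-\frac{(r+4-2p)^2(r+2-k)(r-2k)}{(r^2-4)(r-2k+4)}\,e\\
&-\frac{(p-1)^2(r+2-k)(r+1-k)}{k-1}\,\gamma .
\end{align*}
Here $e,\gamma\geq0$. We have $0<r+4-2p\leq r+2-p$ and $(r+2-k)\frac{r-2k}{r-2k+4}\leq r-4$. So the right-hand side is at least $(r+2-p)^2\,\Psi(y)$, where
\[
\Psi(y)=\frac k{r(r+1)}-\frac e{r+2}-4k\rho\,\gamma,\qquad \rho=\frac k{k-1}\cdot\frac{(r+2-k)(r+1-k)}{(r+2-p)^2}.
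\]
From $(r+2-k)(r+1-k)<(r+\frac32-k)^2\leq(r+2-\frac p2)^2$ we get
\[
\rho<\frac k{k-1}\Bigl(1+\frac{p}{2(r+2-p)}\Bigr)^2 .
\]
If $k\geq5$, then $\rho<\frac54\cdot\frac94=\frac{45}{16}$, because $p\leq r/2$. If $k\leq4$, then $p\leq9$, and $r\geq40$ gives $\rho<2\,(\frac{25}{22})^2<\frac{45}{16}$.

The function $\Psi$ is affine in $y$. By \eqref{eq:range}, it suffices to show that it is positive at $y_0$ and at $\frac1{r+1}$. At $y=y_0$ we have $\gamma=0$ and $e<1/r$, so $\Psi>0$. At $y=\frac1{r+1}$ we have
\[
e=\frac1{r(r+1)},\qquad\gamma=\frac{3(r+4)}{(r+1)(r-1)(r^2-4)}<\frac3{r(r+1)(r-5)},
\]
since $(r-1)(r^2-4)-r(r+4)(r-5)=16r+4$. Hence
\[
r(r+1)\,\Psi>k-\frac1{42}-4k\cdot\frac{45}{16}\cdot\frac3{35}=\frac k{28}-\frac1{42}>0 .\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:three}
Suppose that $n\geq3$ and $h=h^1(X,E_3)>0$. Then
\[
\frac1h>\frac{(r-2)^2}{3(r+2)(r+6)}-\frac{2r}{(r+1)(r-2)} .
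\]
In particular, $h\leq5$ if $n\geq20$, and $h\leq3$ if $n\geq34$.
\end{theorem}
\begin{proof}
We use Notation \ref{not:Q} for an orthonormal basis of $H^1(E_3)$. Set $f=(Q_1,Q_1)$ and $A=Q_1-t/r$, so that $(A,A)=f-1/r\leq0$. The classes $t$, $\widehat A$ and $G_2$ are pairwise orthogonal in $\cH(E_2)$, and their common orthogonal complement is negative definite. So $(Q_2,Q_2)$ is at most the sum of the squares of the projections of $Q_2$ to these three classes.

The projection to $t$ has square $1/d_2$. Splitting $A$ into its components in $\fg$ and $\fp$, and applying \eqref{eq:A1} and \eqref{eq:A4} with $k=2$, we see that $|(\widehat A,\widehat A)|\leq(r-2)\,|(A,A)|$. Since $(Q_2,\widehat A)=2(A,A)$, the projection to $\widehat A$ has square at most
\[
\frac4{r-2}\,(A,A)\leq\frac r{d_2}\Bigl(f-\frac1r\Bigr),
\]
where we used $d_2=(r+1)(r-2)/2$. Let $-\beta\leq0$ be the square of the projection to $\R G_2$. We obtain $(Q_2,Q_2)\leq rf/d_2-\beta$, and \eqref{eq:opposite} with $k=2$ gives
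\begin{equation}\label{eq:beta}
\beta\leq\Bigl(\frac1h+\frac r{d_2}\Bigr)f .
\end{equation}

In particular $f\geq0$. We also have $(C,C)=y>0$ and $(Q_1,t)=(C,t)=1$. The reverse Cauchy--Schwarz inequality in $\cH(T)$ yields $x>0$ and $x^2\geq fy$. By Lemma \ref{lem:D} and \eqref{eq:norms},
\[
(Q_2,G_2)=-\frac{r-2}{r+2}\,x-\frac2{(r+1)(r+2)},\qquad -(G_2,G_2)=\frac{3(r+6)(y-y_0)}{r+2}.
\]
The first number is nonzero, so $G_2\neq0$ and
\[
\beta=\frac{(Q_2,G_2)^2}{-(G_2,G_2)}>\frac{(r-2)^2\,x^2}{3(r+2)(r+6)\,y}\geq\frac{(r-2)^2}{3(r+2)(r+6)}\,f .
\]
Comparing with \eqref{eq:beta}, we get $f>0$ and then the stated inequality. Its right-hand side increases with $r$. It exceeds $1/6$ for $r=40$, and $1/4$ for $r=68$.
\end{proof}

\begin{cor}\label{cor:absolute}
There is an absolute constant $K$ such that every IHS orbifold of dimension at least four satisfies $h^{p,1}\leq b_2+K$ for odd $p$, and $h^{p,1}\leq b_3/2+K$ for even $p$.
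\end{cor}
\begin{proof}
By \eqref{eq:hodge} and the last two theorems, it remains to bound $h^1(E_k)$ for $3\leq k\leq n\leq19$. Here $0<y\leq1/7$ by \eqref{eq:range}, so $(C_{E_k},C_{E_k})\geq\min(d_k'/7,\,d_k'')>0$ by Lemma \ref{lem:casimir}. Now apply Proposition \ref{prop:rank}.
\end{proof}

\subsection{Sharp inequalities in low dimension}

\begin{theorem}\label{thm:sharp}
Set $h=h^1(X,E_n)=h^{n,1}-h^{n-2,1}$.
\begin{enumerate}
\item If $n=2$, then $(b_2-3)\,h\leq23-b_2$.
\item If $n=3$, then $(2b_2-1)\,h\leq114-3b_2$.
\item If $n=5$ and $h>0$, then $(17b_2-184)\,h\leq656-18b_2$ and $b_2\leq24$.
\end{enumerate}
Equality holds for all the manifolds in Table \ref{table}.
\end{theorem}

\begin{table}[ht]
\caption{Equality cases; the Hodge numbers are from \cite{GS93,MRS18,dCRS21}}\label{table}
\begin{tabular}{l|c|c|c|c|c}
type & $\mathrm{K3}^{[2]}$ & $\mathrm{Kum}_2$ & $\mathrm{K3}^{[3]}$ & $\mathrm{OG6}$ & $\mathrm{OG10}$\\ \hline
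$n$ & 2 & 2 & 3 & 3 & 5\\
$b_2$ & 23 & 7 & 23 & 8 & 24\\
$h^{n,1}-h^{n-2,1}$ & 0 & 4 & 1 & 6 & 1
\end{tabular}
\end{table}

\begin{proof}
The triple $(d_n,d_n',d_n'')$ is $(5,2,1)$ for $n=2$ and $(14,5,2)$ for $n=3$. Proposition \ref{prop:rank} and Lemma \ref{lem:casimir} give, respectively,
\[
(h+5)(1-5y)\leq4,\qquad(h+14)(2-9y)\leq25 .
\]
Inserting the bounds $y\leq1/(b_2+2)$ and $y\leq1/(b_2+4)$ from \eqref{eq:range} proves (1) and (2).

For (3), use Notation \ref{not:Q} with $r=10$, $p=5$ and an orthonormal basis of $H^1(E_5)$. By \eqref{eq:norms} and Proposition \ref{prop:lorentz}, $\widehat{C_0}$ vanishes in $\cH(E_5)$. Thus $(Q_1,C_0)=0$, and $(Q_k,\widehat{C_0})=0$ for every $k$. Put $z=y-y_0=y-\frac1{88}$. Lemma \ref{lem:D} and \eqref{eq:norms} give
\[
(Q_2,G_2)=-\frac7{220},\qquad(G_2,G_2)=-4z,\qquad(Q_3,G_3)=-\frac{21}{220},\qquad(G_3,G_3)=-24z .
\]
In particular $z>0$. We have $d_2=44$ and $d_3=110$. Projecting $Q_k$ to the span of $t$ and $G_k$, we find
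\[
(Q_2,Q_2)\leq\frac1{44}-\frac{49}{193600\,z},\qquad(Q_3,Q_3)\leq\frac1{110}-\frac{147}{387200\,z}.
\]
Now \eqref{eq:opposite} with $k=3$ becomes
\[
h\,(3520z-147)+8800z-98\geq0 .
\]
The left-hand side increases with $z$, and $z\leq\frac1{b_2+8}-\frac1{88}$ by \eqref{eq:range}. Substituting this value and multiplying by $(b_2+8)/11$ gives $(17b_2-184)\,h\leq656-18b_2$. For $b_2\geq25$ this would force $241h\leq206$, so $b_2\leq24$. The equality cases are checked by substitution.
\end{proof}

\subsection{Centres of divisorial contractions}

\begin{cor}\label{cor:centre}
Let $X$ be a projective IHS orbifold of dimension at least $40$, and let $\pi\colon X\to\overline X$ be a birational morphism onto a normal projective variety. Let $Z\subset\overline X$ be a subvariety of codimension two which is the image of a prime exceptional divisor, and let $\widetilde Z$ be a resolution of $Z$. Then $h^{2,0}(\widetilde Z)\leq6$, and every holomorphic form of degree at least three on $\widetilde Z$ is divisible by the $2$-form induced by $\sigma$.
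\end{cor}
\begin{proof}
The variety $\overline X$ has canonical, hence rational, singularities. The class of $\sigma$ vanishes on algebraic curves, so it comes from $H^2(\overline X,\C)$ by \cite[(12.1.3)]{KM92}. Near the generic point of $Z$ the map $\pi$ is semismall, with one-dimensional fibres over $Z$. There $R^2\pi_*\Q_X(1)$ is the permutation local system on the components of the fibres, so it has a constant summand.

Since $X$ is a rational homology manifold, the decomposition theorem \cite{Sai90} shows that $IH^{*-2}(Z)(-1)$ is a direct summand of $H^*(X)$, compatibly with the Hodge structures and with the action of $H^*(\overline X)$. Its part of type $(j+1,1)$ is $IH^{j,0}(Z)=H^{j,0}(\widetilde Z)$. Therefore $H^{j,0}(\widetilde Z)/\sigma H^{j-2,0}(\widetilde Z)$ embeds in $H^{j+1,1}(X)/\sigma H^{j-1,1}(X)$. The latter space is $H^1(E_{j+1})$ if $j<n$, and zero otherwise. We conclude by Theorems \ref{thm:vanishing} and \ref{thm:three}.
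\end{proof}

\begin{rem}
For instance, $Z$ cannot be birational to a product of two IHS varieties of dimension at least four, since such a product has $h^{4,0}=3$ and $h^{2,0}=2$. One factor can be a surface, as it is for the Hilbert--Chow morphism.
\end{rem}

\appendix
\section{Traces on primitive exterior powers}\label{appendix}

We keep the notation of Section \ref{subsec:rep}. A trace without subscript is taken in $W$.

\begin{lemma}
Let $2\leq k\leq n$. For $Y\in\fg$ and $A\in\fp$ we have
\begin{align}
\tr_{E_k}Y^2&=d_k'\tr Y^2,\label{eq:A1}\\
\tr_{E_k}Y^4&=(d_k'-6d_k'')\tr Y^4+3d_k''\,(\tr Y^2)^2,\label{eq:A2}\\
\tr_{E_k}(\widehat A\,Y^2)&=d_k'\,\frac{r-2k}{r-2}\,\tr(AY^2),\label{eq:A3}\\
\tr_{E_k}\widehat A^{\,2}&=d_k'\,\frac{(r-2k)(r+2)}{(r-2)(r-2k+4)}\,\tr A^2.\label{eq:A4}
\end{align}
\end{lemma}
\begin{proof}
Let $\pm x_1,\dots,\pm x_n$ be the eigenvalues of $Y$, and put $z_i=2\cosh x_i-2=x_i^2+x_i^4/12+\cdots$. The trace of $\exp Y$ on $E_k$ is the coefficient of $u^k$ in $(1-u^2)\prod_i\bigl((1+u)^2+uz_i\bigr)$. This coefficient is
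\[
d_k+d_k'\sum_iz_i+d_k''\sum_{i<j}z_iz_j+\cdots,
\]
and its terms of degree two and four in the $x_i$ give \eqref{eq:A1} and \eqref{eq:A2}.

The representation $\fp$ is irreducible and occurs once in $\Sym^2\fg$. So \eqref{eq:A3} and \eqref{eq:A4} hold up to constants, which we find on one example. Write $W=H\oplus H'$, with $H$ a quaternionic line and $H'$ its orthogonal complement. Let $\Pi$ be the projector onto $H$. Take $A=\Pi-2/r$, and take $Y$ with eigenvalues $\pm1$ on $H$ and zero on $H'$. Then $\tr A^2=\tr(AY^2)=2(r-2)/r$.

Under $\Sp(1)\times\Sp(n-1)$ we have the multiplicity-free decomposition
\[
E_k=E_k(H')\ \oplus\ H\otimes E_{k-1}(H')\ \oplus\ E_{k-2}(H'),
\]
where the first summand is zero if $k=n$. The last summand is embedded by $w\mapsto\bigl(\omega-\frac{\omega'}{n-k+1}\bigr)\wedge w$, with $\omega$ and $\omega'$ the symplectic bivectors of $H$ and $H'$. Since $|\omega\wedge w|^2=|w|^2$ and $|\omega'\wedge w|^2=(n-k+1)|w|^2$, the operator $\widehat\Pi$ acts on the three summands by the scalars
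\[
0,\qquad1,\qquad\ell=\frac{2(n-k+1)}{n-k+2}.
\]
On $E_k$, the square of $Y$ is the projector onto the middle summand, which has dimension $2d_k'$. As $\widehat A=\widehat\Pi-2k/r$, we get $\tr_{E_k}(\widehat AY^2)=2d_k'(r-2k)/r$. This proves \eqref{eq:A3}.

Finally, $\tr_{E_k}\widehat A=0$ by Schur's lemma, and $\widehat\Pi^{\,2}=\ell\,\widehat\Pi+(1-\ell)Y^2$ on $E_k$. Using \eqref{eq:ratios}, we obtain
\[
\tr_{E_k}\widehat A^{\,2}=\frac{2k\,d_k}r\Bigl(\ell-\frac{2k}r\Bigr)+2(1-\ell)\,d_k'=d_k'\,\frac{r-2k}{r-2k+4}\Bigl(\frac{4(r+1)}r-2\Bigr),
\]
which proves \eqref{eq:A4}.
\end{proof}

\begin{thebibliography}{BGMM25}

\bibitem[Bai56]{Bai56} W.~L. Baily, The decomposition theorem for $V$-manifolds, \emph{Amer. J. Math.} 78 (1956).

\bibitem[BS22]{BS22} T.~Beckmann and J.~Song, Second Chern class and Fujiki constants of hyperk\"ahler manifolds, arXiv:2201.07767.

\bibitem[BGMM25]{BGMM25} V.~Bertini, A.~Grossi, M.~Mauri and E.~Mazzon, Terminalizations of quotients of compact hyperk\"ahler manifolds by induced symplectic automorphisms, \emph{\'Epijournal G\'eom. Alg\'ebrique} 9 (2025).

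\bibitem[BH20]{BH20} J.~Bonifacio and K.~Hinterbichler, Bootstrap bounds on closed Einstein manifolds, \emph{J. High Energy Phys.} (2020), no.~10.

\bibitem[Cam04]{Cam04} F.~Campana, Orbifoldes \`a premi\`ere classe de Chern nulle, in \emph{The Fano Conference}, Univ. Torino, 2004.

\bibitem[dCRS21]{dCRS21} M.~A. de Cataldo, A.~Rapagnetta and G.~Sacc\`a, The Hodge numbers of O'Grady 10 via Ng\^o strings, \emph{J. Math. Pures Appl.} 156 (2021).

\bibitem[DKPW26]{DKPW26} M.~Donten-Bury, G.~Kapustka, B.~Piroddi and T.~Wawak, A symplectic fourfold, arXiv:2604.06851.

\bibitem[EMq26]{EMq26} P.~Engel and L.~Marquand, Classification of hyperk\"ahler manifolds, in \emph{Report on the first Jane Street Math+AI Workshop}, arXiv:2612.50916.

\bibitem[EM26]{EM26} P.~Engel and M.~Mauri, Hyperk\"ahler SYZ conjecture, arXiv:2610.12277.

\bibitem[FWWZ26]{FWWZ26} J.~Fu, B.~Wang, S.~Wang and Z.~Zheng, A sharp bound for the second Betti number of hyperk\"ahler sixfolds, arXiv:2610.15803.

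\bibitem[FWZ26]{FWZ26} J.~Fu, S.~Wang and Z.~Zheng, The second Betti number of hyperk\"ahler manifolds in high dimensions, arXiv:2612.20935.

\bibitem[FM21]{FM21} L.~Fu and G.~Menet, On the Betti numbers of compact holomorphic symplectic orbifolds of dimension four, \emph{Math. Z.} 299 (2021).

\bibitem[Fuj87]{Fuj87} A.~Fujiki, On the de Rham cohomology group of a compact K\"ahler symplectic manifold, \emph{Adv. Stud. Pure Math.} 10 (1987).

\bibitem[GS93]{GS93} L.~G\"ottsche and W.~Soergel, Perverse sheaves and the cohomology of Hilbert schemes of smooth algebraic surfaces, \emph{Math. Ann.} 296 (1993).

\bibitem[Gua01]{Gua01} D.~Guan, On the Betti numbers of irreducible compact hyperk\"ahler manifolds of complex dimension four, \emph{Math. Res. Lett.} 8 (2001).

\bibitem[HS01]{HS01} N.~Hitchin and J.~Sawon, Curvature and characteristic numbers of hyper-K\"ahler manifolds, \emph{Duke Math. J.} 106 (2001).

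\bibitem[Jia23]{Jia23} C.~Jiang, Positivity of Riemann--Roch polynomials and Todd classes of hyperk\"ahler manifolds, \emph{J. Algebraic Geom.} 32 (2023).

\bibitem[Kap99]{Kap99} M.~Kapranov, Rozansky--Witten invariants via Atiyah classes, \emph{Compositio Math.} 115 (1999).

\bibitem[KM92]{KM92} J.~Koll\'ar and S.~Mori, Classification of three-dimensional flips, \emph{J. Amer. Math. Soc.} 5 (1992).

\bibitem[Maz26]{Maz26} E.~Mazzon, Terminalizations of quotients of Fano varieties of lines on cubic fourfolds, arXiv:2602.16492.

\bibitem[Men22]{Men22} G.~Menet, Thirty-three deformation classes of compact hyperk\"ahler orbifolds, preprint, 2022.

\bibitem[MRS18]{MRS18} G.~Mongardi, A.~Rapagnetta and G.~Sacc\`a, The Hodge diamond of O'Grady's six-dimensional example, \emph{Compos. Math.} 154 (2018).

\bibitem[OA26]{OA26} OpenAI, The strong hyperk\"ahler SYZ conjecture, preprint, 2026.

\bibitem[RW97]{RW97} L.~Rozansky and E.~Witten, Hyper-K\"ahler geometry and invariants of three-manifolds, \emph{Selecta Math.} 3 (1997).

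\bibitem[Sai90]{Sai90} M.~Saito, Mixed Hodge modules, \emph{Publ. Res. Inst. Math. Sci.} 26 (1990).

\bibitem[Sal82]{Sal82} S.~Salamon, Quaternionic K\"ahler manifolds, \emph{Invent. Math.} 67 (1982).

\bibitem[Sal96]{Sal96} S.~Salamon, On the cohomology of K\"ahler and hyper-K\"ahler manifolds, \emph{Topology} 35 (1996).

\bibitem[Ver96]{Ver96} M.~Verbitsky, Hyperholomorphic bundles over a hyper-K\"ahler manifold, \emph{J. Algebraic Geom.} 5 (1996).

\end{thebibliography}

\end{document}
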